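\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\n}{\mathfrak n}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\End}{End}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newenvironment{proof}{\par\noindent{\it Proof.}\ }{\hfill$\square$\par\medskip}
\begin{document}

\begin{center}{\Large\bf A Square-Root Exponent in Ado's Theorem}\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}{\large\bf Abstract}\end{center}

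We prove that every complex Lie algebra of dimension $n$ has a faithful representation of dimension at most $\exp(n^{1/2+o(1)})$. The general bounds in the literature are exponential in $n$. The result comes from a structure theorem: for every $s$, a nilpotent Lie algebra of dimension $n$ has a characteristic ideal of class at most $s$ and codimension at most $n^{1+o(1)}/s$. This trade-off is optimal up to the factor $n^{o(1)}$. As a consequence, every Lie algebra of dimension $n$ embeds in a Lie algebra of dimension at most $\exp(n^{1/2+o(1)})$ which carries a left-symmetric structure and a nondegenerate skew-symmetric solution of the classical Yang-Baxter equation.

\section{Introduction}

By Ado's theorem ([1]), every finite-dimensional complex Lie algebra $\g$ is a Lie algebra of matrices. Let $\mu(\g)$ be the least possible size of these matrices. Interest in $\mu(\g)$ grew out of Milnor's question on affine structures on solvable Lie groups ([2]), which Benoist answered by finding a nilpotent $\g$ with $\mu(\g)>\dim\g+1$ ([3]). How large $\mu(\g)$ can be is a basic problem of the subject (see the survey [4]).

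The invariant $\mu$ also governs embeddings into left-symmetric algebras and the classical Yang-Baxter equation (CYBE)
\begin{equation}
[r_{12},r_{13}]+[r_{12},r_{23}]+[r_{13},r_{23}]=0 .
\end{equation}
An algebra $A$ is left-symmetric if $(xy)z-x(yz)$ is symmetric in $x,y$. Its commutator Lie algebra $\g(A)$ acts faithfully on $A\oplus\C$ by $x\cdot(y,t)=(xy+tx,0)$. Bai ([5]) showed that $\sum_i(e_i\otimes e_i^*-e_i^*\otimes e_i)$ is a nondegenerate solution of (1.1) in $\g(A)\ltimes A^*$. Conversely, a Lie algebra with a nondegenerate skew-symmetric solution is symplectic, so it is of the form $\g(A)$ ([6]). Let $\mu_{\rm YB}(\g)$ be the least dimension of a Lie algebra which contains $\g$ and has such a solution. Since matrix algebras are left-symmetric,
\begin{equation}\label{yb}
\mu(\g)-1\le\mu_{\rm YB}(\g)\le2\mu(\g)^2 .
\end{equation}

Exact values of $\mu$ are known in special cases, for instance in dimension at most $4$ ([7]). General upper bounds go back to Birkhoff's truncation of the enveloping algebra ([8]). Burde ([9], see also [4]) obtained $\mu(\g)\le3\cdot2^n/\sqrt n$ for nilpotent $\g$ of dimension $n$, and $\mu(\g)\le\exp(O(\sqrt n))$ when $\g$ is filiform. Using Neretin's construction ([10]), Burde and Moens ([11]) proved $\mu(\g)=O(2^n)$ for all $\g$.

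Later, Moens ([12]) showed that $\mu(\g)$ is small whenever the radical has a nilpotent ideal whose class and codimension are both small. To deduce a general bound one must find such an ideal. The lower central series does not supply it, since a nilpotent Lie algebra can have $n/2$ generators and class $n/2$.

In this paper we show that such ideals always exist. This brings the exponent $1/2$ of the filiform case to all Lie algebras.

\begin{theorem}\label{A}
For every $\eps>0$ there is $C_\eps$ such that every complex Lie algebra $\g$ of dimension $n$ satisfies
$$\mu(\g)\le\exp\big(C_\eps n^{1/2+\eps}\big).$$
\end{theorem}

\begin{theorem}\label{B}
For every $\eps>0$ there is $C_\eps$ with the following property. Let $\g$ be a nilpotent complex Lie algebra acting by nilpotent operators on $V$, where $\dim\g\le n$ and $\dim V\le n$. For every integer $s\ge1$ there is an ideal $J$ of $\g$ such that every product of $s$ elements of $J$ annihilates $V$ and
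$$\codim J\le C_\eps\,n^{1+\eps}/s .$$
If $V$ is the adjoint module, then $J$ has class at most $s$ and can be chosen characteristic.
\end{theorem}

Theorem \ref{B} is sharp up to the factor $n^\eps$ (Section 6). We do not prove a lower bound for $\mu$ matching Theorem \ref{A}.

The proof has two main parts. A moment map argument in the manner of Kempf and Ness ([13]) proves Theorem \ref{B} with an extra term of size about $\dim V$ in the codimension. We therefore apply it only to a few short subquotients of $V$ and of $\g$, which we call windows. Then we show that these few windows control the whole of $V$. Roughly speaking, a long product which behaves differently inside and outside a window of $V$ gives rise to many nonzero commutators, and one of them must pass through a chosen window of $\g$.

In Section 2 we replace ideals by weightings. Section 3 contains the moment map argument, and Section 4 contains two combinatorial lemmas. Theorem \ref{B} is proved in Section 5. Theorem \ref{A} and its applications are proved in Section 6, and Section 7 is a summary.

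Unless stated otherwise, Lie algebras and modules are complex and finite-dimensional. We use right modules, so that products are read from left to right, and the adjoint action is $y\cdot x=[y,x]$. A module is called nilpotent if every element acts nilpotently. If $J$ is an ideal, then each $VJ^s$ is a submodule. Hence $VJ^s=0$ if and only if every product of elements of $\g$ with at least $s$ factors in $J$ annihilates $V$.

\section{Weightings and ideals}

A {\it weighting} of a vector space $E$ is a function $u:E\setminus0\to\mathbb R$ such that every $E_{\ge t}=\{u\ge t\}\cup\{0\}$ is a subspace. A basis $(e_i)$ is {\it adapted} to $u$ if $u(\sum c_ie_i)=\min\{u(e_i):c_i\ne0\}$. Any assignment of values to a basis defines a weighting in this way. Any two weightings have a common adapted basis, as do any two flags.

Let $\g,V,n$ be as in Theorem \ref{B}. Call a product $x_1\cdots x_l$ {\it nonzero} if $Vx_1\cdots x_l\ne0$. By Engel's theorem this forces $l<n$. For a positive weighting $u$ of $\g$ with adapted basis $(e_i)$, put
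$$\hgt(u)=\max\Big\{\sum_i u(x_i):x_1\cdots x_l\text{ is nonzero}\Big\},\qquad
\cost(u)=\sum_i\max(0,1-u(e_i)).$$
By multilinearity, the height can be computed from products of the $e_i$. For $H\ge1$ let
$$c(H)=\min\{\cost(u):u\text{ has values in }[1/n,1],\ \hgt(u)\le H\}.$$
The constant weighting $1/n$ shows that $c(H)\le n$. Also $c(H)=0$ for $H\ge n$.

The minimum exists for the following reason. An ordered basis enters only through the list of its nonzero products, and there are finitely many possible lists. For each list we optimize a continuous function of the values over a compact set. The same reasoning applies to every extremum over weightings or gauges below.

\begin{lemma}\label{ideal}
For $H\ge1$ there is an ideal $J$ of codimension at most $2c(H)$ such that a nonzero product has at most $2H$ factors in $J$. If $V$ is the adjoint module, $J$ can be chosen invariant under all linear and semilinear automorphisms of $\g$.
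\end{lemma}

\begin{proof}
Let $u$ attain $c(H)$, and let $J$ be the ideal generated by $\g_{\ge1/2}$. Then $\codim J\le2c(H)$. The ideal $J$ is spanned by commutators involving an element of $\g_{\ge1/2}$, which gives the bound on the number of factors.

For invariance we use uniqueness of an optimal filtration, as in [14]. Among the weightings attaining $c(H)$, choose $u$ with $\sum u(e_i)^2$ least. If there were two choices, their mean in a common adapted basis would have the same cost, height at most $H$, and a smaller sum of squares. So $u$ is unique, and $J$ is invariant.
\end{proof}

\section{Moment maps and small modules}

The aim of this section is the following estimate.

\begin{prop}\label{small}
There is a function $\zeta(n)=n^{o(1)}$ with the following property. Let $W$ be a nilpotent $\g$-module of dimension $D$, and let the image of $\g$ in $\End W$ have dimension $N\le n$. For every integer $k_0\ge\zeta(n)$ there is an ideal $J$ with
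$$WJ^{k_0}=0,\qquad\codim J\le\zeta(n)\,(D+N/k_0).$$
\end{prop}

On matrices we use the inner product $\langle X,Y\rangle=\tr XY^*$, with norm $|X|$. The operator norm is $\|X\|$. In the next two lemmas, $\h$ is an $N$-dimensional Lie algebra of nilpotent $D\times D$ matrices, and $M$ is an even integer with $4D\le M\le N$.

\begin{lemma}\label{moment}
Let $y_1,\dots,y_N$ be an orthogonal basis of $\h$ with $\sum\min(|y_i|^2,1/M)\ge1/2$. Then $\Omega=\sum[y_i,y_i^*]$ satisfies $\|\Omega\|\ge M/(16ND)$.
\end{lemma}

\begin{proof}
Let $v_i=y_i/|y_i|$, and let $\Pi$ be the orthogonal projection onto $\h$. If an operator $L$ preserves $\h$, then $\tr\Pi[L,L^*]=|(1-\Pi)L^*\Pi|^2$. Take $L=\ad y_i$, so that $L^*=\ad y_i^*$, and sum over $i$:
\begin{equation}\label{trace}
\sum_{i,l}|(1-\Pi)[y_i^*,v_l]|^2=\tr(\Pi\ad\Omega)\le2N\|\Omega\|.
\end{equation}
By Engel's theorem, $\h$ is orthogonal to the space of its adjoints. Hence $|(1-\Pi)Z|^2+|(1-\Pi)Z^*|^2\ge|Z|^2$ for every matrix $Z$.

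Choose $0\le\lambda_i\le\min(|y_i|^2,1/M)$ with $\sum\lambda_i=1/2$, and put $z_i=\sqrt{\lambda_i}\,v_i$. Since $[z_i^*,z_l]^*=[z_l^*,z_i]$, inequality (\ref{trace}) gives
$$S:=\sum_{i,l}|[z_i^*,z_l]|^2\le4N\|\Omega\|/M .$$

On the other hand, with $\Phi(Z)=\sum z_iZz_i^*$,
$$S=\tr\Big(\sum z_iz_i^*\Big)^2+\tr\Big(\sum z_i^*z_i\Big)^2-2\,{\rm Re}\sum_l\lambda_l\langle\Phi v_l,v_l\rangle .$$
Each of the first two terms is at least $1/(4D)$. The Hilbert-Schmidt norm of $\Phi$ satisfies $|\Phi|^2=\sum_{i,l}|\langle z_i,z_l\rangle|^2=\sum\lambda_i^2\le1/(2M)$. By the Cauchy-Schwarz inequality, the last sum has absolute value at most $1/(2M)$. Thus $S\ge1/(2D)-1/M\ge1/(4D)$.
\end{proof}

\begin{lemma}\label{unstable}
There are bases $(e_a)$ of $\C^D$ and $(x_i)$ of $\h$, and real numbers $\alpha_a,\beta_i$, such that
\begin{equation}\label{lower}
x_ie_b\in{\rm span}\{e_a:\alpha_a\le\alpha_b-\beta_i\}.
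\end{equation}
Moreover $\sum|\alpha_a|\le20ND/M$, all $\beta_i\ge-1/D$, and fewer than $M$ of the $\beta_i$ are less than $1$.
\end{lemma}

\begin{proof}
For $\beta\in\mathbb R^N$ let $t(\beta)$ be the mean of its $M$ smallest entries. Put
$$p(\alpha,\beta)=\frac{M}{20ND}\sum_a|\alpha_a|-t(\beta)+D\max(0,-\min_i\beta_i).$$
This function is convex, positively homogeneous, and symmetric in each group of variables.

Fix a basis $(x_l^0)$ of $\h$. For $(A,B)\in GL_D\times GL_N$ put $y_i=A(\sum_lx^0_lB_{li})A^{-1}$. Let $P(A,B)$ be the value of $p$ at the logarithms of the singular values of $A$ and $B$. By Horn's inequalities ([15]), the vector of logarithmic singular values of a product is majorized by the sum of the decreasingly ordered vectors of its factors. So $P$ is subadditive on $GL_D\times GL_N$. Consider
$$f(A,B)=\tfrac12\sum|y_i|^2+P(A,B).$$

Suppose that $f$ has a minimum at $(A,B)$. Multiplying $B$ on the right by a unitary matrix, we may assume that the $y_i$ are orthogonal, with decreasing norms. Replace $A$ by $e^{\tau X}A$, where $X$ is Hermitian and $\tau\downarrow0$. Subadditivity gives
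$$\tr X\Omega\ge-\frac M{20ND}\,\tr\sqrt{X^2},$$
so $\|\Omega\|\le M/(20ND)$. Next multiply the columns of $B$ with index $i>M/2$ by $e^\tau$. In the same way we get $\sum_{i>M/2}|y_i|^2\ge1/2$. Whether or not $|y_{M/2}|^2\ge1/M$, it follows that $\sum\min(|y_i|^2,1/M)\ge1/2$. This contradicts Lemma \ref{moment} for $A\h A^{-1}$.

So $f$ is bounded above along a sequence which leaves every compact set. Write its terms as $A=U_1e^{\tau\alpha}U$ and $B=U'e^{\tau\beta}U_2$. Here the $U$'s are unitary, $\alpha$ and $\beta$ are real diagonal, $|(\alpha,\beta)|=1$, and $\tau\to\infty$. Pass to a subsequence along which $U,U',\alpha,\beta$ converge, and keep these names for the limits.

Let $(e_a)$ be the columns of $U^{-1}$, and let $x_i=\sum_lx^0_lU'_{li}$. If the $(a,b)$ entry of $x_i$ in this basis is nonzero, then $\alpha_a-\alpha_b+\beta_i\le0$, since otherwise $f$ would grow exponentially in $\tau$. This is (\ref{lower}). Boundedness of $f$ also gives $p(\alpha,\beta)\le0$.

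If $\alpha=0$, then all $\beta_i\le0$ and $\beta\ne0$, so $p>0$. Hence $\alpha\ne0$, and therefore $t(\beta)>0$. Rescale so that $t(\beta)=1$. Then the $M$-th smallest $\beta_i$ is at least $1$, and $p\le0$ gives the other two assertions.
\end{proof}

\noindent{\it Proof of Proposition \ref{small}.} We may assume $1\le D\le n$, since otherwise the kernel of the action will do. Let $d=\lceil\sqrt{\log_2n}\,\rceil+1$ and $T=2^d$. Let $M\ge4D$ be even, and put $\theta=20TN/M$ and $l=\lceil2\theta+3\rceil$.

We first find submodules $W_1\subset W_2\subset W$ and an ideal $J$ with
$$\codim J<M,\qquad W_2J^l\subset W_1,\qquad\dim(W_1\oplus W/W_2)\le D/T .$$
If the image of $\g$ has dimension less than $M$, take the kernel, with $W_1=0$ and $W_2=W$. Otherwise apply Lemma \ref{unstable}. Let $W_1$ be generated by the $e_a$ with $\alpha_a<-\theta-1$, and $W_2$ by those with $\alpha_a\le\theta$. Let $J$ be the preimage of the ideal generated by the $x_i$ with $\beta_i\ge1$.

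A nonzero product of the $x_i$ has fewer than $D$ factors. So its factors with $\beta_i<0$ together raise $\alpha$ by less than $1$. Hence $W_1$ involves only $\alpha_a<-\theta$, the module $W_2$ involves only $\alpha_a<\theta+1$, and $W_2J^l\subset W_1$. At most $D/T$ indices have $|\alpha_a|>\theta$, which gives the dimension bound.

If $J'^{\,l'}$ annihilates $W_1\oplus W/W_2$, then $(J\cap J')^{l+2l'}$ annihilates $W$. We repeat the construction on $W_1\oplus W/W_2$ with the same $M$ and $\theta$. As $T^d>D$, after $d$ steps we obtain an ideal of codimension at most $dM$ whose $(2^dl)$-th power annihilates $W$.

Finally, put $\zeta(n)=80\,d\,4^d$, and let $M$ be the least even integer with $M\ge4D+80\cdot4^dN/k_0$. Then $2^dl\le k_0$ and $dM\le\zeta(n)(D+N/k_0)$. \hfill$\square$

\section{Lie polynomials and difference sets}

Consider words in distinct symbols, where each symbol carries a vector $(\omega,f)$ with $\omega>0$. A word determines a polygonal path from the origin, which is the graph of a function. The {\it area} of the word is the integral of this function. Its {\it slope} is the slope of the chord joining the endpoints.

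We say that a Lie polynomial {\it represents} a word $z$ if, in the free associative algebra, it equals $z$ plus a linear combination of permutations of $z$ of strictly smaller area. The next lemma is a geometric variant of the standard bracketing of Lyndon words ([16]).

\begin{lemma}\label{lyndon}
{\rm(a)} If $P,P'$ represent $z,z'$, and $z$ has larger slope than $z'$, then $[P,P']$ represents $zz'$.

{\rm(b)} If all interior vertices of the path of $z$ lie strictly above its chord, then some Lie polynomial represents $z$.
\end{lemma}

\begin{proof}
Let $(\omega,f)$ and $(\omega',f')$ be the total vectors of $z$ and $z'$. For permutations $y,y'$ of $z,z'$, the areas of $yy'$ and $y'y$ exceed ${\rm area}(y)+{\rm area}(y')$ by $f\omega'$ and $f'\omega$ respectively. Since $f\omega'>f'\omega$, this proves (a).

For (b), cut the word at an interior vertex closest to the chord. Both parts satisfy the hypothesis, and the first has larger slope. Use induction and (a).
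\end{proof}

The second lemma is the usual random construction of abelian Cayley expanders ([17]).

\begin{lemma}\label{differences}
Let $w_d\ge0$ for $d\in\mathbb Z/\nu$, and let $0<\gamma\le1$. There is a set ${\cal D}\subset\mathbb Z/\nu$ with
$$\sum_{d\in\cal D}w_d\le34\,\gamma^{-2}\log(16\nu)\cdot\frac1\nu\sum_dw_d$$
which meets $A'-A$ whenever $|A|,|A'|\ge\gamma\nu$.
\end{lemma}

\begin{proof}
Choose $t=\lceil16\gamma^{-2}\log(16\nu)\rceil$ independent uniform elements $d_1,\dots,d_t$. Apply Hoeffding's inequality to real and imaginary parts. With probability greater than $1/2$, every nontrivial character has mean of absolute value at most $\gamma/\sqrt2$ on the $d_i$. By Markov's inequality, the bound on the weights holds with probability at least $1/2$. Fix an outcome with both properties. Parseval's identity gives
$$\frac1t\sum_i|(A+d_i)\cap A'|\ge\frac{|A||A'|}\nu-\frac\gamma{\sqrt2}\sqrt{|A||A'|}>0 .$$
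\end{proof}

\section{Windows and ideals of small codimension}

In this section we prove Theorem \ref{B}. Fix an integer $q\ge3$, and put $\eps=1/q$ and $r=q^3$. Constants $C$ depend only on $q$, and factors $n^{o(1)}$ depend only on $n$ and $q$. We assume that $n$ is large in terms of $q$.

Choose $H\in\{1,2,4,\dots\}$ maximizing $c(H)H^{1-\eps}$, and put $m=c(H)$. We shall prove
\begin{equation}\label{goal}
mH^{1-\eps}\le n^{1+4\eps}.
\end{equation}
This gives $c(H')\le n^{1+5\eps}/H'$ for every power of two $H'$. For $s\ge3$, apply Lemma \ref{ideal} with $s/4\le H'<s/2$. For $s\le2$, take $J=0$. As $q$ is arbitrary, Theorem \ref{B} follows.

Suppose that (\ref{goal}) fails. Since $0<m\le n$, we have $n^{4\eps}\le H<n$ and $mH^{1-\eps}\ge n$.

\subsection*{Step I. Parameters and admissible weightings}

Choose powers of two $k,j$ with
$$n^{2\eps^2}\le k<2n^{2\eps^2},\qquad n^{3\eps}\le j<2n^{3\eps}.$$
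Let $\rho$ be the largest power of two with $j\rho^r\le H$. Then $4\le\rho\le n^{\eps^3}$. For $0\le i\le r$ put
$$L_i=j\rho^i,\qquad\delta_i=2^{-1-10i},\qquad\eta_i=24^{-i}/8,\qquad k_0=\Big\lfloor\frac{\delta_rk}{256\rho}\Big\rfloor .$$
We have $2^{-r}H\le L_r\le H$, $k_0\ge\zeta(n)$, and $k_0+2\le\delta_rk/(128\rho)$. Let $\theta$ be the largest number of the form $2^{-a}$, $a\in\mathbb N$, with $4\theta H\log_2(2n)\le\eta_rL_r$. Then $1/\theta\le C\log n$.

For each power of two $R$ with $1\le R\le H$, apply Lemma \ref{ideal} at height $H/R$. Let $I_R$ be the sum of the resulting ideals over all $R'\ge R$. These ideals decrease as $R$ grows. By the choice of $H$,
$$\codim I_R\le2c(H/R)\le2mR^{1-\eps}.$$
A nonzero product has at most $4H/R$ factors in $I_R$.

Put $I=I_{k/\theta}$. Call a weighting $u$ of $\g$ {\it admissible} if
$$u(x)=\theta\max\{R:x\in I_R\}\ \text{ for }x\in I\setminus0,\qquad u(x)\in[1/n,1]\ \text{ for }x\notin I .$$
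Weights at most $1$ are called {\it short}. The others are at least $k$ and are called {\it long}. Summing over $R$ shows that
\begin{equation}\label{long}
\text{the long factors of a nonzero product have total weight at most }\eta_rL_r .
\end{equation}

Until Step V, fix an admissible $u$ with $\hgt(u)\ge H$. Let $\g^t$ be the span of the Lie monomials of total weight at least $t$. Let $V^t$ be the sum of the spaces $Vx_1\cdots x_l$, $l\ge0$, of total weight at least $t$. These filtrations give an $\mathbb R$-graded Lie algebra $\gr\g$ and a graded module $\gr V$. Put $N(t)=\codim\g^t$. For every power of two $t\ge k$,
\begin{equation}\label{growth}
N(t)\le2m(t/\theta)^{1-\eps}\le n^{o(1)}mt^{1-\eps}.
\end{equation}
Indeed, if $t/\theta\le H$ then $\g^t\supset I_{t/\theta}$, and otherwise $N(t)\le n\le mH^{1-\eps}$.

A {\it letter} of weight $\omega$ is a nonzero element of $E_\omega=\g_{\ge\omega}/\g_{>\omega}$. It defines an element of $\gr_\omega\g$. A {\it top word} is a sequence of letters of total weight $\hgt(u)$ which does not annihilate $\gr_0V$. The letters of a top word $w$ occupy consecutive intervals of $[0,\hgt(u)]$, whose lengths are their weights. Let $\Lambda_w(t)$ be the indicator function of the part occupied by long letters.

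A {\it gauge} $\phi$ assigns a number in $[0,1]$ to each short letter, so that $-\phi$ is a weighting of each $E_\omega$ with $\omega\le1$. Its {\it size} $|\phi|$ is the sum of its values on adapted bases of these spaces. The maximum of two gauges is a gauge, of size at most the sum of their sizes. Let $\phi_w(t)$ be the value of $\phi$ on the letter of $w$ at position $t$, with $\phi_w(t)=0$ on long letters.

Our aim is a gauge of small size which has a large integral along every top word. It will tell us which weights to lower.

\subsection*{Step II. Windows}

A {\it window} is a module $X^t/X^{t+k}$, where $X=V$ or $X=\g$. The ideal $\g^k$ annihilates every window. Given windows of total dimension $D$, apply Proposition \ref{small} to their direct sum, and let $J$ be the resulting ideal. Define a gauge $\chi$ to be $0$ on the image of $J\cap\g_{\ge\omega}$ in $E_\omega$, and $1$ elsewhere. Then
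\begin{equation}\label{size}
|\chi|\le\codim J\le\zeta(n)\big(D+N(k)/k_0\big).
\end{equation}
For each of the given windows $X^t/X^{t+k}$, this gauge has the following property.

\begin{quote}
(W)\quad A word of weight $\omega$ containing at least $k_0$ short letters with $\chi=0$ annihilates $\gr_{t'}X$, provided $t\le t'$ and $t'+\omega<t+k$.
\end{quote}
Indeed, a suitable lift of the word maps $X^t$ into $X^{t+k}$.

Fix $0\le i<r$. In Steps II--IV we abbreviate
$$(L,\delta,\eta)=(L_i,\delta_i,\eta_i),\qquad(L',\delta',\eta')=(L_{i+1},\delta_{i+1},\eta_{i+1}),$$
and we put $\kappa=k/2$, $\nu=L'/\kappa$ and $\gamma=\delta/(64\rho)$.

The windows $\g^{(d-1)\kappa}/\g^{(d+1)\kappa}$, $0\le d<\nu$, have total dimension at most $2N(L')$. Apply Lemma \ref{differences} with their dimensions as the $w_d$, obtaining ${\cal D}\subset\{0,\dots,\nu-1\}$. Let $\chi_i$ be the gauge attached to the windows with $d\in\cal D$. By (\ref{growth}) and (\ref{size}), all the $|\chi_i|$ and the number $\zeta(n)N(k)/k_0$ are at most
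\begin{equation}\label{Q1}
Q_1=n^{o(1)}m\big(\rho^2kj^{-\eps}+\rho k^{-\eps}\big)\le m\,n^{-\eps^3+o(1)} .
\end{equation}

\subsection*{Step III. From a short interval to a long one}

Let $[p,p+L']\subset[0,L_r]$ and $p\le a\le p+L'/2$. An {\it $a$-rearrangement} of a top word $w$ is a top word obtained by permuting those letters of $w$ which lie entirely in $[a,p+L']$.

\begin{lemma}\label{core}
Let $\phi\ge\chi_i$ be a gauge, and let $w$ be a top word with $\int_p^{p+L'}\Lambda_w\le\eta'L'$. Suppose that every $a$-rearrangement $w'$ of $w$ satisfies $\int_a^{a+L}\phi_{w'}\ge\delta L$. Then
$$\int_a^{p+L'}\phi_w\ge\delta L'/256 .$$
\end{lemma}

\begin{proof}
Suppose not. Put $\sigma=\delta/64$ and $h=\delta L/2$. Give a short letter $x$ of weight $\omega$ the vector $(\omega,\omega(\phi(x)-\sigma))$, and give a long letter the vector $(\omega,0)$.

The letters lying entirely in $[a,p+L']$ occupy an interval $[a_1,b_1]$. Let $F$ be their path on this interval, with $F(a_1)=0$. Replace $w$ by an $a$-rearrangement for which the area of this path is least. This changes none of our assumptions.

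Short letters occupy measure at most $2$ of $[a,p+L']\setminus[a_1,b_1]$. So they occupy at least $L'/2-\eta'L'-2\ge L'/4$ of $[a_1,b_1]$. Hence
$$F(b_1)<\delta L'/256-\sigma L'/4=0 .$$
At the point $\min(a+L,b_1)$ we have $F\ge\delta L-2-\sigma L\ge h+1$. Along a single letter $F$ rises by at most $1$. So there is a vertex $t_0\le a_1+L$ with $F(t_0)\ge h$.

\smallskip
{\it Records.} Define
\begin{align*}
g^-(t)&=F(t_0)-F(t)-\tfrac h{4L}(t_0-t)&&(a_1\le t\le t_0),\\
g^+(t)&=F(t_0)-F(t)-\tfrac h{4L'}(t-t_0)&&(t_0\le t\le b_1).
\end{align*}
Both functions vanish at $t_0$ and are at least $3h/4$ at the other endpoint. As $t$ moves away from $t_0$, they increase at rate at most $1$, and they decrease along long letters. Call a vertex a left (right) {\it record} if $g^-$ (respectively $g^+$) is strictly larger there than at all vertices nearer to $t_0$ on that side, including $t_0$. Successive record values differ by at most $1$.

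A {\it start} is a left record with value in $[h/2,3h/4]$. An {\it end} is a right record with value in $[h/8,h/4]$.

Let $s$ be a start and $e$ an end. Then $F(t_0)-F(s)\in[h/2,h]$ and $F(t_0)-F(e)\in[h/8,h/2]$. Since $F$ falls at rate at most $\sigma$, we have $e-s\ge h/(8\sigma)=4L$. So
\begin{equation}\label{slope}
0\le\frac{F(e)-F(s)}{e-s}\le\frac h{4L}.
\end{equation}
For vertices $t\in(s,t_0]$, the record property gives $F(t)-F(s)>\frac h{4L}(t-s)$. For vertices $t\in[t_0,e)$ it gives $F(t)>F(e)$. Thus the path over $[s,e]$ lies strictly above its chord. By Lemma \ref{lyndon}(b), the corresponding factor of $w$ is represented by a Lie polynomial.

\smallskip
{\it Choice of a start and an end.} Divide $[p,p+L')$ into $\nu$ half-open cells of length $\kappa$. The values of the starts come within $1$ of every point of $[h/2,3h/4]$, and those in one cell differ by at most $\kappa$. So at least $h/(4(\kappa+2))\ge h/(32\kappa)=\gamma\nu$ cells contain a start.

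For a cell containing an end, let its {\it spread} be the difference of the values of $g^+$ at its last and first ends. It is at most $\kappa$. The sum of $(\text{spread}+2)$ over these cells is at least $h/8$. Cells of spread less than $k_0$ contribute at most $(k_0+2)\nu\le h/32$. So at least $\gamma\nu$ cells have spread at least $k_0$.

By the choice of $\cal D$, there are a cell containing a start $s$ and a cell of spread at least $k_0$ whose indices differ by some $d\in\cal D$. Starts precede ends, so this is an equality of integers and not only of residues. Let $e_0<\dots<e_l$ be the ends in the second cell. They are consecutive records, and
\begin{equation}\label{inwindow}
(d-1)\kappa<e_0-s<e_l-s<(d+1)\kappa .
\end{equation}
We have $F(e_0)-F(e_l)\ge k_0$. Only short letters with $\phi<\sigma$ lower $F$, each by at most $1$, and these have $\chi_i=0$. So $[e_0,e_l]$ contains at least $k_0$ short letters with $\chi_i=0$.

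\smallskip
{\it The contradiction.} At the vertices inside $[e_{b-1},e_b]$ we have $g^+\le g^+(e_{b-1})<g^+(e_b)$. So the factor on this interval lies strictly above its chord and has negative slope. Let $Z_b$ represent it, and let $P_0$ represent the factor on $[s,e_0]$. By (\ref{slope}) and Lemma \ref{lyndon}(a),
$$P=[\cdots[[P_0,Z_1],Z_2],\dots,Z_l]$$
represents the factor on $[s,e_l]$.

Evaluate $P$ in $\gr\g$. It is a linear combination of elements $P_0\cdot z$, where $P_0\in\gr_{e_0-s}\g$ and $z$ is a permutation of the factor on $[e_0,e_l]$. All of these vanish by (W) and (\ref{inwindow}). Hence $P=0$ in $\gr\g$.

Therefore $w$ acts on $\gr V$ as a linear combination of words which are obtained by permuting the letters in $[s,e_l]$ and have smaller area. By minimality, each of these annihilates $\gr_0V$. This contradicts the fact that $w$ is a top word.
\end{proof}

\subsection*{Step IV. Averaging}

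\begin{lemma}\label{induction}
Let $0\le i\le r$, and let $p\ge0$ be a multiple of $L_i$ with $p+L_i\le L_r$. There is a gauge $\phi_{i,p}$ of size at most
$$\zeta(n)(2/\rho)^i\dim(V^p/V^{p+L_i})+(i+1)Q_1$$
such that, for every top word $w$,
$$\int_p^{p+L_i}\Lambda_w\le\eta_iL_i\quad\Longrightarrow\quad\int_p^{p+L_i}(\phi_{i,p})_w\ge\delta_iL_i .$$
\end{lemma}

\begin{proof}
For $i=0$, take the gauge $\chi$ attached to the windows $V^t/V^{t+k}$ with $t=p,p+k,\dots,p+j-k$. Its size is bounded by (\ref{size}). By (W), short letters of a top word with $\chi=0$ occupy at most $k_0+2\le k/4$ of each $[t,t+k)$. So $\int_p^{p+j}\chi_w\ge j-j/8-j/4\ge j/2$.

Now we pass from $i$ to $i+1$. Let $a$ range over the $\rho/2$ points $p,p+L,\dots,p+L'/2-L$. Put $\phi^a=\max(\phi_{i,a},\chi_i)$, and let $S$ be the mean of the sizes $|\phi^a|$. By induction, $S$ satisfies the size bound required for $\phi_{i+1,p}$.

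The {\it pattern} of a word is the sequence of the weights of its letters. It determines $\Lambda$. Let $\cal P$ be the finite set of patterns of top words with $\int_p^{p+L'}\Lambda\le\eta'L'$. We may assume that it is nonempty. For $\pi\in\cal P$ put
$$f_\pi(\phi)=\min\Big\{\int_p^{p+L'}\phi_w:w\text{ a top word of pattern }\pi\Big\}.$$
By multilinearity, the minimum is attained on words in any adapted bases.

Given two gauges, we form $(1-\tau)\phi+\tau\psi$ in common adapted bases. The size is affine under this operation, and each $f_\pi$ is concave. By iteration, any finite family of gauges has an {\it average}: a gauge whose size is the mean of their sizes, and on which each $f_\pi$ is at least the mean of its values on the family.

To stop a rearrangement from moving long letters onto $[a,a+L]$, we introduce the bonus
$$b(\pi)=\delta'\int_p^{p+L'}e^{-(t-p)/L}\Lambda_\pi(t)\,dt,\qquad0\le b(\pi)\le\delta'L'.$$
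Let $\phi^0$ maximize
$$\Psi(\phi)=\min_{\pi\in\cal P}\big(f_\pi(\phi)-b(\pi)\big)$$
among gauges of size at most $S$. If $\Psi(\phi^0)\ge\delta'L'$, take $\phi_{i+1,p}=\phi^0$. Suppose instead that $\Psi(\phi^0)<\delta'L'$. Call $\pi$ {\it critical} if it attains the minimum in $\Psi(\phi^0)$. For critical $\pi$,
\begin{equation}\label{critical}
f_\pi(\phi^0)<2\delta'L'=\delta L'/512 .
\end{equation}

Put $G_\pi(a)=\int_a^{p+L'}e^{-(t-a)/L}\Lambda_\pi(t)\,dt$. Summing a geometric series gives $\sum_aG_\pi(a)\le2\eta'L'$. So at least half of the points $a$ satisfy $G_\pi(a)\le8\eta'L$. Call these {\it good} for $\pi$.

Let $\pi$ be critical, let $a$ be good for $\pi$, and let $w$ attain $f_\pi(\phi^0)$. Let $w'$ be an $a$-rearrangement of $w$, with pattern $\pi'$. Then $\pi'\in\cal P$ and $f_{\pi'}(\phi^0)\le f_\pi(\phi^0)$. Since $\pi$ is critical, $b(\pi')\le b(\pi)$. The two functions $\Lambda$ agree before $a$, so $G_{\pi'}(a)\le G_\pi(a)$. Hence
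$$\int_a^{a+L}\Lambda_{w'}\le e\,G_{\pi'}(a)\le24\eta'L=\eta L .$$
By induction, $\int_a^{a+L}\phi^a_{w'}\ge\delta L$. Lemma \ref{core} now gives
\begin{equation}\label{gain}
\int_p^{p+L'}\phi^a_w\ge\delta L'/256 .
\end{equation}

Put $\psi^a=(1-\tau)\phi^0+\tau\phi^a$ for small $\tau>0$. For every $\pi$ we have $f_\pi(\psi^a)\ge(1-\tau)f_\pi(\phi^0)$. If $\pi$ is critical and $a$ is good for it, then
$$f_\pi(\psi^a)\ge(1-\tau)f_\pi(\phi^0)+\tau\delta L'/256 .$$
Indeed, (\ref{gain}) gives this inequality for the basis words attaining $f_\pi(\phi^0)$. For the finitely many other basis words it holds once $\tau$ is small.

Let $\psi$ be an average of the $\psi^a$. Then $|\psi|\le S$. For critical $\pi$, by (\ref{critical}),
$$f_\pi(\psi)\ge(1-\tau)f_\pi(\phi^0)+\tau\delta L'/512>f_\pi(\phi^0).$$
For the other patterns, $f_\pi(\psi)-b(\pi)>\Psi(\phi^0)$ when $\tau$ is small. So $\Psi(\psi)>\Psi(\phi^0)$, a contradiction.
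\end{proof}

\subsection*{Step V. Lowering the weights}

Put $Q=\zeta(n)(2/\rho)^rn+(r+1)Q_1$, which does not depend on $u$. By (\ref{Q1}) and the choice of $\rho$,
\begin{equation}\label{Q}
Q\le n^{1+3\eps+o(1)}/H+m\,n^{-\eps^3+o(1)} .
\end{equation}
Let $\lambda=\delta_rL_r/(2Q)$. Choose an admissible $u$ minimizing $\hgt(u)+\lambda\cost(u)$.

Suppose that $\hgt(u)\ge H$, and take $\phi=\phi_{r,0}$ from Lemma \ref{induction}. Then $|\phi|\le Q$. By (\ref{long}), every top word satisfies $\int\phi_w\ge\delta_rL_r$. Choose bases of the $E_\omega$, adapted to $\phi$ when $\omega\le1$, and lift them to a basis of $\g$. On its short elements replace $u$ by
$$u'=u-\tau\phi\cdot(u-1/n).$$
For small $\tau>0$ this weighting is admissible, and $\cost(u')\le\cost(u)+\tau Q$.

A nonzero basis product of weight $\hgt(u)$ gives a top word and has fewer than $n$ factors. So its weight drops by at least $\tau(\delta_rL_r-1)$. The finitely many other nonzero basis products have smaller weight. Hence $\hgt(u')\le\hgt(u)-\tau(\delta_rL_r-1)$ for small $\tau$. Since $\delta_rL_r-1>\lambda Q$, this contradicts minimality.

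Thus $\hgt(u)<H$, and the weighting $\min(u,1)$ shows that $m\le\cost(u)$.

For comparison, take a weighting attaining $c(4H)$, and a basis adapted both to it and to the flag $(I_R)$. Reset the weights of the basis elements in $I$ to their admissible values. The result is admissible and has cost at most $c(4H)$. Its height is at most $5H$ by (\ref{long}). By the minimality of $u$ and the choice of $H$,
$$m\le\cost(u)\le c(4H)+5H/\lambda\le4^{\eps-1}m+CQ\le m/2+CQ .$$
Together with (\ref{Q}), this gives $mH\le n^{1+3\eps+o(1)}$. So (\ref{goal}) holds for large $n$, contrary to our supposition. Theorem \ref{B} is proved. \hfill$\square$

\section{Faithful representations and CYBE}

We now pass from ideals to representations. This step follows Birkhoff ([8]) and Moens ([12]), and we include the short argument.

\medskip
\noindent{\it Proof of Theorem \ref{A}.} We use Neretin's embedding ([10]) in the form given in [11, Section 4.1]: a complex Lie algebra $\g$ embeds in $\mathfrak p\ltimes\n$, where $\mathfrak p$ is the quotient of $\g$ by its nilradical, which is reductive, and $\n$ is nilpotent of the same dimension as the radical of $\g$.

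Let $s=\lceil\sqrt n\,\rceil$. By Theorem \ref{B}, $\n$ has a characteristic ideal $J$ of class at most $s$ and codimension $m\le C_\eps n^{1/2+\eps}$. In characteristic zero, $J$ is then stable under all derivations of $\n$.

Give the elements of $J$ weight $n$, and all other elements weight $1$. Let $\n^t$ be the span of the Lie monomials of weight at least $t$. A nonzero Lie monomial has at most $n$ entries, and at most $s$ of them lie in $J$. So $\n^{T+1}=0$ for $T=(s+1)n$.

Choose a basis adapted to this filtration, and give each basis element its filtration degree. Let $K\subset U(\n)$ be the span of the Poincar\'e-Birkhoff-Witt monomials of degree greater than $T$. Since $[\n^t,\n^{t'}]\subset\n^{t+t'}$, the space $K$ is a two-sided ideal. It is stable under derivations, and $K\cap\n=0$.

So $\mathfrak p\ltimes\n$ acts on $U(\n)/K$, with $\n$ acting faithfully by multiplication and $\mathfrak p$ by derivations. A monomial of degree at most $T$ has at most $s+1$ factors in $\n^n\supset J$. There are at most $m$ other basis elements, and each occurs at most $T$ times. Hence
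$$\dim U(\n)/K\le(n+1)^{s+1}(T+1)^m\le\exp\big(C'_\eps n^{1/2+\eps}\log(2n)\big).$$
Add a faithful representation of the reductive algebra $\mathfrak p$ of dimension at most $n$. The direct sum is faithful on $\mathfrak p\ltimes\n$, and hence on $\g$. Since $\eps$ is arbitrary, the theorem follows. \hfill$\square$

\medskip
Theorem \ref{A} and (\ref{yb}) give the following.

\begin{cor}
Every complex Lie algebra of dimension $n$ is a Lie subalgebra of a left-symmetric algebra $A$ of dimension at most $\exp(n^{1/2+o(1)})$. It therefore lies in the Lie algebra $\g(A)\ltimes A^*$, which satisfies the same dimension bound and has a nondegenerate skew-symmetric solution of CYBE.
\end{cor}

There is also a consequence for discrete groups.

\begin{cor}
Every finitely generated torsion-free nilpotent group of Hirsch length $n$ is a group of unitriangular integer matrices of size at most $\exp(n^{1/2+o(1)})$.
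\end{cor}

\begin{proof}
The group embeds in $\exp\n$, where $\n$ is its rational Malcev Lie algebra, of dimension $n$. By Lemma \ref{ideal}, the ideal $J\subset\n\otimes\C$ is stable under ${\rm Aut}(\C/\mathbb Q)$, so it is defined over $\mathbb Q$. The module $U(\n)/K$ is then rational, faithful and nilpotent. Exponentiate it, and conjugate by a diagonal matrix to clear the denominators of finitely many generators.
\end{proof}

Finally, we check that Theorem \ref{B} is sharp up to $n^\eps$. Let $\g$ have basis $e_1,\dots,e_n$ with $[e_a,e_b]=(b-a)e_{a+b}$, where $e_c=0$ for $c>n$. A subalgebra of codimension $m\le n-2$ contains elements $x,y$ whose lowest terms are $e_a,e_b$ with $a<b\le m+2$. The coefficient of $e_{b+sa}$ in $(\ad x)^sy$ is nonzero as long as $b+sa\le n$. So if the subalgebra has class at most $s$, then
$$(m+2)(s+1)>n .$$

\section{Summary}

A nilpotent Lie algebra of dimension $n$ has, for every $s$, a characteristic ideal of class at most $s$ and codimension at most $n^{1+o(1)}/s$. The truncated Witt algebra shows that this is essentially the best possible, even among subalgebras. Taking $s$ near $\sqrt n$ gives the bound $\exp(n^{1/2+o(1)})$ in Ado's theorem for all complex Lie algebras. The same bound holds for embeddings into left-symmetric algebras and into Lie algebras with a nondegenerate skew-symmetric classical $r$-matrix.

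The Witt example also shows that the sum of the class and the codimension cannot in general be made smaller than about $2\sqrt n$. An exponent below $1/2$ would therefore need a different construction of representations. Whether $1/2$ is the true exponent for $\mu$ is not decided here.

\begin{center}{\bf Reference}\end{center}
\begin{description}
\item[{[1]}] I.D. Ado, The representation of Lie algebras by matrices, Uspekhi Mat. Nauk 2 (1947), no. 6, 159-173.
\item[{[2]}] J. Milnor, On fundamental groups of complete affinely flat manifolds, Adv. Math. 25 (1977) 178-187.
\item[{[3]}] Y. Benoist, Une nilvari\'et\'e non affine, J. Diff. Geom. 41 (1995) 21-52.
\item[{[4]}] D. Burde, Left-symmetric algebras, or pre-Lie algebras in geometry and physics, Cent. Eur. J. Math. 4 (2006) 323-357.
\item[{[5]}] C. Bai, A unified algebraic approach to the classical Yang-Baxter equation, J. Phys. A 40 (2007) 11073-11082.
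\item[{[6]}] B.Y. Chu, Symplectic homogeneous spaces, Trans. Amer. Math. Soc. 197 (1974) 145-159.
\item[{[7]}] Y.-F. Kang, C.-M. Bai, Refinement of Ado's theorem in low dimensions and application in affine geometry, arXiv:0711.3836.
\item[{[8]}] G. Birkhoff, Representability of Lie algebras and Lie groups by matrices, Ann. Math. 38 (1937) 526-532.
\item[{[9]}] D. Burde, On a refinement of Ado's theorem, Arch. Math. 70 (1998) 118-127.
\item[{[10]}] Yu.A. Neretin, A construction of finite-dimensional faithful representation of Lie algebra, arXiv:math/0202190.
\item[{[11]}] D. Burde, W.A. Moens, Faithful Lie algebra modules and quotients of the universal enveloping algebra, arXiv:1006.2062.
\item[{[12]}] W.A. Moens, Representing Lie algebras using approximations with nilpotent ideals, arXiv:1703.00338.
\item[{[13]}] G. Kempf, L. Ness, The length of vectors in representation spaces, Lecture Notes in Math. 732, Springer, Berlin (1979) 233-243.
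\item[{[14]}] G. Kempf, Instability in invariant theory, Ann. Math. 108 (1978) 299-316.
\item[{[15]}] A. Horn, On the singular values of a product of completely continuous operators, Proc. Nat. Acad. Sci. USA 36 (1950) 374-375.
\item[{[16]}] C. Reutenauer, Free Lie algebras, Oxford University Press, Oxford (1993).
\item[{[17]}] N. Alon, Y. Roichman, Random Cayley graphs and expanders, Random Structures Algorithms 5 (1994) 271-284.
\end{description}

\end{document}
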